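\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\dc}{\Delta_{\mathscr C}}
\newcommand{\tv}{d_{\rm TV}}
\newcommand{\M}{\mathscr M}
\newcommand{\F}{\mathcal F}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Normal approximation over convex sets without independence:\\
a necessary and sufficient condition and sharp dimension dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

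\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for normal approximation over all convex subsets of $\R^d$. It applies to arbitrary random vectors, with constants that do not depend on $d$. A law is close to the Gaussian over convex sets if and only if, after a small change in total variation, it is the middle term of a three-term martingale whose two ends are close to the Gaussian in $\chi^2$-divergence. The same holds for every log-concave limit. The key is a smoothing inequality that passes from convex sets to convex functions with no perimeter factor.

We also prove limit theorems for $n$ dependent summands of norm $O(\sqrt{d/n})$. For martingales with constant conditional covariance, and for sums with a dependency graph of bounded degree, the error has the optimal order $d/\sqrt n$ unless $d$ is at most polylogarithmic in $n$. It tends to zero throughout the optimal range $d=o(\sqrt n)$. For martingales with random conditional covariance we bound the relative error. In that setting the factor $d^{1/4}$, recently removed for independent sums, returns and cannot be avoided.

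\medskip
\noindent\emph{MSC:} Primary 60F05; secondary 60E15, 60G42, 62E17.

\noindent\emph{Keywords:} multivariate central limit theorem, convex sets, convex order, smoothing inequality, martingales, local dependence, dependence on dimension.
\end{abstract}

\section{Introduction and main results}
In a fixed dimension, weak convergence to a nondegenerate Gaussian law is automatically uniform over convex sets, by a theorem of Ranga Rao~\cite{rao}. When the dimension $d$ grows, the usual substitute for this principle is a smoothing inequality. One replaces the indicator of a convex set by a function of the Euclidean distance to the set. The price is the Gaussian perimeter, which can be of order $d^{1/4}$ \cite{ball,nazarov}. This factor appears in the Berry--Esseen bounds of Bentkus~\cite{bentkus} and Rai\v c~\cite{raic}. Ling~\cite{ling} and Zhilova~\cite{zhilova} recently removed it for sums of independent vectors. Zhilova also identified $d=o(\sqrt n)$ as the exact range of the central limit theorem under uniform bounds on coordinate fourth moments.

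Both proofs rely on independence. Convex confidence regions, however, are also needed for stochastic approximation, time series and network statistics, where the leading term is a martingale or a locally dependent sum. This leaves two questions. Which property of a random vector is \emph{equivalent} to normal approximation over convex sets? Does the range $d=o(\sqrt n)$ survive dependence?

Theorems~\ref{thm:smooth} and~\ref{thm:criterion} answer the first question for all random vectors. Theorems~\ref{thm:mart}--\ref{thm:lower} address the second for martingales and dependency graphs with bounded summands.

For laws $\nu,\mu$ on $\R^d$, or for random vectors with these laws, put
\[
 \dc(\nu,\mu)=\sup\{|\nu(A)-\mu(A)|:A\subseteq\R^d\text{ convex and Borel}\}.
\]
We write $\mu\psi=\int\psi\,d\mu$. The vector $Z$ has the standard Gaussian law $\gamma$. The letters $c,C$ denote positive universal constants.

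\subsection{A necessary and sufficient condition}
Define
\[
 \delta(\nu,\mu)=\sup\{|\nu\psi-\mu\psi|:\psi\text{ convex and Lipschitz},\ \Var_\mu\psi\le1\},
\]
with $\delta=\infty$ if $\nu$ has no first moment. No bound is placed on the Lipschitz constant.

\begin{theorem}[Dimension-free smoothing inequality]\label{thm:smooth}
If $\mu$ has a log-concave density on $\R^d$, then every law $\nu$ satisfies
\[
 \dc(\nu,\mu)\le4\sqrt{\delta(\nu,\mu)}.
\]
\end{theorem}

Let $\M(\nu,\mu)$ be the infimum of all $\varepsilon>0$ for which there is a martingale $(Y_-,Y,Y_+)$ in $\R^d$ with
\[
 \tv(Y,\nu)\le\varepsilon,\qquad
 \chi^2(Y_-\,\|\,\mu)\le\varepsilon^2,\qquad
 \chi^2(Y_+\,\|\,\mu)\le\varepsilon^2 .
\]
Here $\chi^2(\mu'\|\mu)=\int(d\mu'/d\mu-1)^2d\mu$. A constant martingale with law $\mu$ shows that $\M\le1$.

\begin{theorem}[Characterization of the convex-set distance]\label{thm:criterion}
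If $\mu$ has a log-concave density on $\R^d$, then every law $\nu$ satisfies
\[
 \bigl(\M(\nu,\mu)/48\bigr)^2\le\dc(\nu,\mu)\le5\sqrt{\M(\nu,\mu)} .
\]
Hence, for any dimensions $d_n$, any laws $\nu_n$ on $\R^{d_n}$ and any $\mu_n$ with log-concave densities, $\dc(\nu_n,\mu_n)\to0$ if and only if $\M(\nu_n,\mu_n)\to0$.
\end{theorem}

The martingale constructed in the proof has a stronger property: the densities of $Y_\pm$ with respect to $\mu$ lie between $1-48\sqrt{\dc}$ and $1+48\sqrt{\dc}$.

\begin{remark}
The exponent in Theorem~\ref{thm:smooth} is optimal. Take $\mu=\mathcal N(0,1)$ and $0<h\le1$, and move the mass of $[-h,h]$ to the origin. Then $\dc\ge ch$. A convex function of variance at most one has bounded slope on $[-1,1]$, so $\delta\le Ch^2$. We do not claim that the exponents in Theorem~\ref{thm:criterion} are optimal.
\end{remark}

\subsection{Martingales with random conditional covariance}
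For martingale differences $(\xi_k,\F_k)_{k\le n}$ in $\R^d$, write
\[
 M_k=\sum\nolimits_{i\le k}\xi_i,\qquad
 \Sigma_k=\E[\xi_k\xi_k^T\mid\F_{k-1}],\qquad
 V_k=\sum\nolimits_{i\le k}\Sigma_i .
\]

\begin{theorem}[Absolute and relative errors]\label{thm:mart}
Suppose that $\|\xi_k\|\le\tau\le1/e$ for all $k$. Fix numbers $0=t_0\le t_1\le\dots\le t_n=1$ and $\varepsilon\ge0$, and let $\alpha=\P(\max_k\|V_k-t_kI_d\|>\varepsilon)$. Then
\begin{equation}\label{eq:abs}
 \dc(M_n,Z)\le Cd^{1/4}\bigl(\varepsilon+\tau\sqrt{\log(d/\tau)}\bigr)^{1/2}+\alpha .
\end{equation}
Moreover, let $A$ be a convex Borel set with $p=\P(Z\notin A)>0$, and put
\[
 L=\log(e/p),\qquad
 \kappa=\bigl(\varepsilon+\tau\sqrt{L+\log(d/\tau)}\bigr)\bigl(\sqrt{dL}+L\bigr).
\]
If $\kappa\le c$, then
\begin{equation}\label{eq:rel}
 |\P(M_n\notin A)-p|\le Cp\sqrt\kappa+\alpha .
\end{equation}
\end{theorem}

Inequality \eqref{eq:rel} is a moderate deviation bound of Cram\'er type over all convex sets. For fixed $d$, $\varepsilon=\alpha=0$ and $\tau\asymp n^{-1/2}$, the relative error vanishes in the full Cram\'er zone $L=o(n^{1/3})$.

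\subsection{Berry--Esseen inequalities for dependent sums}
A graph on $\{1,\dots,n\}$ is a \emph{dependency graph} for $\xi_1,\dots,\xi_n$ if any two disjoint vertex sets with no edge between them index independent families. The set $N_i$ consists of $i$ and its neighbors.

\begin{theorem}[Optimal dimension dependence]\label{thm:be}
Let $\xi_1,\dots,\xi_n$ be centered, with $\|\xi_i\|\le\tau$, and let $W=\sum_i\xi_i$ have covariance $I_d$. Assume one of the following.
\begin{enumerate}
\item[\textup{(a)}] The $\xi_k$ are martingale differences with $\Sigma_k=I_d/n$. Put $\lambda=\tau$.
\item[\textup{(b)}] The $\xi_i$ have a dependency graph with $|N_i|\le D$, and $\sum_i\Var(\xi_i)\preceq KI_d$. Put $\lambda=KD^2\tau$.
\end{enumerate}
Then
\[
 \dc(W,Z)\le C\lambda\bigl(\sqrt d+d^{3/8}\log^{5/2}(e+1/\lambda)\bigr).
\]
\end{theorem}

The bound tends to zero whenever $\lambda\sqrt d\to0$. In the typical case $\lambda\asymp\sqrt{d/n}$, this is the condition $d=o(\sqrt n)$, and the error is $O(d/\sqrt n)$ as soon as $d\ge\log^{20}n$. We do not claim that the logarithmic term is sharp.

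\subsection{Matching lower bounds}
The i.i.d.\ simplex example in \cite[Theorem~1.4(i)]{zhilova} has $\lambda=\sqrt{d/n}$ and error at least $c\min\{1,d/\sqrt n\}$. It satisfies both (a) and (b). So the term $\lambda\sqrt d$ and the range $d=o(\sqrt n)$ in Theorem~\ref{thm:be} are optimal. The next result matches \eqref{eq:abs}.

\begin{theorem}[Lower bound for martingales]\label{thm:lower}
For every $d\ge1$, $0<\varepsilon\le1/2$ and $0<\tau\le1/e$, some martingale satisfies the assumptions of Theorem~\ref{thm:mart} with $\alpha=0$ and
\[
 \dc(M_n,Z)\ge c\min\{1,d^{1/4}\sqrt\varepsilon\}.
\]
\end{theorem}

Thus, when $\alpha=0$ and $\tau\sqrt{\log(d/\tau)}\le\varepsilon\le1/2$, the worst-case error has exact order $\min\{1,d^{1/4}\sqrt\varepsilon\}$.

\subsection{Discussion of the perimeter factor}
Smoothing by the Euclidean distance gives every facet of a polytope a boundary layer of the same width. Lemma~\ref{lem:gauge} gives each facet its own width, chosen by a variational problem. The resulting convex function has little mass near zero and an exponential upper tail, with no dependence on $d$. It may be very steep, but comparisons in the convex order do not involve its gradient. This is why no perimeter appears in Theorems~\ref{thm:smooth} and~\ref{thm:criterion}.

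The perimeter does matter for a process that can react to the boundary. The martingale in Theorem~\ref{thm:lower} decides whether to use its last $\varepsilon I_d$ of covariance after seeing on which side of the boundary it lies.

\subsection{Related work and comparison with our results}
The bounds in \cite{ling,zhilova} are for independent summands. They allow unbounded summands and have no logarithmic term, so Theorem~\ref{thm:be} does not contain them. They are sufficient conditions whose sharpness is established in the worst case, whereas Theorem~\ref{thm:criterion} applies to each law separately.

For a general vector $W$, Zhai~\cite{zhai} proved that $\dc(W,Z)\le5d^{1/6}W_2(W,Z)^{2/3}$, where $W_2$ is the quadratic Wasserstein distance. Theorem~\ref{thm:smooth} is a dimension-free and affine-invariant counterpart, and Theorem~\ref{thm:criterion} supplies a converse. The latter is analogous to Strassen's description of the Prokhorov distance by couplings~\cite{strassen}. We know of no earlier dimension-free characterization of the convex-set distance.

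Convex-set bounds under local dependence were developed by Rinott and Rotar~\cite{rr}, Fang and R\"ollin~\cite{fr}, and Fang~\cite{fang}. For bounded degree, Fang's bound has order $d^{1/4}n\tau^3$. This is $d^{7/4}/\sqrt n$ when $\tau\asymp\sqrt{d/n}$, and it requires $d=o(n^{2/7})$.

For real martingales, sharp rates go back to Bolthausen~\cite{bolthausen}, and Cram\'er-type bounds appear in Grama and Haeusler~\cite{gh}. Multivariate martingale approximations include \cite{cmu,wwr} and, over rectangles, \cite{susun}. For independent vectors, relative errors were studied by Osipov~\cite{osipov} in fixed dimension and by Fang and Koike~\cite{fk} for Euclidean balls. To our knowledge, no earlier bound over all convex sets reaches $d=o(\sqrt n)$ for martingales or dependency graphs.

Several ingredients below are classical. The choice of facet weights resembles variational solutions of Minkowski-type problems~\cite{aha}. The comparison of a log-concave tail with an exponential one comes from reliability theory~\cite{bp}. Completing a martingale by a Gaussian with the remaining conditional covariance follows \cite{bolthausen,emz}, and monotonicity in the variance for convex test functions is used as in Hajek~\cite{hajek}. The expansion for dependency graphs follows \cite{bkr}, the recursive use of $\dc$ follows \cite{gotze,bentkus}, and the random polyhedron in the lower bound is Nazarov's~\cite{nazarov}. Convexity along Gaussian perturbations is also central in \cite{zhilova}.

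\subsection{Proof outline and organization of the paper}
\paragraph*{The general criterion.} Section~\ref{sec:gauge} constructs the convex function associated with a polyhedron and proves Theorems~\ref{thm:smooth} and~\ref{thm:criterion}.

\paragraph*{Dependent sums.} Section~\ref{sec:hess} bounds the variation of the Hessian of a Gaussian convolution, mainly in terms of the Hessian itself. Third-order errors can then be absorbed by changing the variance slightly. Section~\ref{sec:mart} applies this to convex functions and proves Theorem~\ref{thm:mart}. Section~\ref{sec:be} applies it to smoothed indicators and proves Theorem~\ref{thm:be}.

\paragraph*{Lower bound.} Theorem~\ref{thm:lower} is proved in Appendix~\ref{sec:lower}.

\section*{Notation}
The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices. The Frobenius norm and inner product are $\|\cdot\|_{\rm F}$ and $\inner{\cdot}{\cdot}$. For a symmetric matrix $S$, put $S[z,z']=z^TSz'$ and $S[z]=S[z,z]$. The vectors $G,G'$ are standard Gaussian and independent of everything else. For $R\succeq0$, put $P_Rf(x)=\E f(x+R^{1/2}G)$, and let $P_v=P_{vI_d}$.

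We use two facts about convex sets $A$. By Ball~\cite{ball}, the Gaussian surface measure of $\partial A$ is at most $4d^{1/4}$. Combined with Ledoux's inequality~\cite{ledoux} (see also \cite{kos}), this gives
\begin{equation}\label{eq:ns}
 \P\bigl(\Ind_A(Z)\ne\Ind_A(\varrho Z+\sqrt{1-\varrho^2}\,G)\bigr)\le Cd^{1/4}\sqrt{1-\varrho},\qquad0\le\varrho\le1 .
\end{equation}

\section{From convex sets to convex functions}\label{sec:gauge}
Throughout this section, $\mu$ has a log-concave density.

\subsection{A convex function adapted to a polyhedron}
Let $A=\{m_j\le0,\ 1\le j\le N\}$, where $N\ge1$ and the $m_j$ are nonconstant affine functions. Call $A$ \emph{reduced} if each set
\[
 E_j=\{m_j>0\}\cap\bigcap\nolimits_{k\ne j}\{m_k\le0\}
\]
has positive $\mu$-measure. For $\mu=\gamma$, every polytope with nonempty interior is reduced when described by its facets.

\begin{lemma}[Reduction to polyhedra]\label{lem:poly}
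Every convex Borel set can be approximated in $(\nu+\mu)$-measure by polytopes with nonempty interior. The supremum defining $\dc(\nu,\mu)$ may be restricted to reduced polyhedra.
\end{lemma}
\begin{proof}
By inner regularity and taking convex hulls, a nonempty convex Borel set is approximated from within by compact convex sets. Each of these is a decreasing intersection of polytopes with nonempty interior. This proves the first claim.

To bound $\nu(A)-\mu(A)$ for a polytope, delete one at a time any constraint with $\mu(E_j)=0$. This preserves $\mu(A)$ and does not decrease $\nu(A)$. The result is reduced or equals $\R^d$.

To bound $\mu(A)-\nu(A)$, assume $\mu(A)>0$, and let $O$ be the interior of the part of $A$ where the density is positive. Then $O$ is convex and $\mu(O)=\mu(A)$. Exhaust $O$ by polytopes with nonempty interior contained in it. These are reduced when described by their facets.
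\end{proof}

\begin{lemma}[Choice of facet weights]\label{lem:gauge}
Let $A$ be reduced and $p=\mu(A^c)$. There are $c_1,\dots,c_N>0$ such that $\phi=\max_jc_jm_j$ and $\psi_t=(\phi-t)_+$ satisfy
\begin{equation}\label{eq:gauge}
 \mu\psi_0=p,\qquad \mu\psi_t\le pe^{-t}\quad\text{for all }t\in\R .
\end{equation}
\end{lemma}
\begin{proof}
For $b\in\R^N$, let $\phi_b=\max_je^{b_j}m_j$. This function is positive exactly on $A^c$. Define
\[
 \Psi(b)=\int_{A^c}(\phi_b-\log\phi_b)\,d\mu .
\]
Under $\mu$, each $m_j$ has a bounded density and a finite mean. Hence $m_j$ and $\Ind_{\{m_j>0\}}\log m_j$ are integrable, and $\Psi$ is finite.

Since $A$ is reduced, no two $m_j$ are positive multiples of each other, so ties in the maximum are $\mu$-null. The integrand is locally Lipschitz in $b$ with an integrable Lipschitz constant. Thus $\Psi$ is continuous, and dominated convergence gives
\[
 \partial_{b_j}\Psi(b)=\int_{A^c\cap \mathcal C_j}(\phi_b-1)\,d\mu,\qquad
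 \mathcal C_j=\{e^{b_j}m_j\ge e^{b_k}m_k\text{ for all }k\}.
\]
The integrand of $\Psi$ is positive, and $\phi_b=e^{b_j}m_j$ on $E_j$. Therefore
\[
 \Psi(b)\ge e^{b_j}\int_{E_j}m_j\,d\mu-b_j\,\mu(E_j)-\int_{E_j}\log m_j\,d\mu ,
\]
which tends to infinity as $|b_j|\to\infty$. So $\Psi$ has a minimizer $b$. Take $c_j=e^{b_j}$.

Let $S_j(t)=\mu(\mathcal C_j\cap\{\phi>t\})$ and $p_j=S_j(0)>0$. The equation $\partial_{b_j}\Psi=0$ says that
\begin{equation}\label{eq:crit}
 \int_0^\infty S_j(t)\,dt=p_j .
\end{equation}
The cell $\mathcal C_j$ is convex and $\phi$ is affine on it. By Pr\'ekopa's theorem~\cite{prekopa}, $S_j$ is log-concave. Hence $h(t)=t+\log(S_j(t)/p_j)$ is concave, with $h(0)=0$.

If $h$ were positive at some $t<0$, it would be negative on $(0,\infty)$, contradicting \eqref{eq:crit}. So $S_j(t)\le p_je^{-t}$ for $t\le0$. On $[0,\infty)$, the difference $S_j(t)-p_je^{-t}$ is nonnegative on an initial interval and negative afterwards, and its integral is zero by \eqref{eq:crit}. It follows that $\int_t^\infty S_j\le p_je^{-t}$ for every real $t$, with equality at $t=0$. Summing over $j$ proves \eqref{eq:gauge}.
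\end{proof}

For smooth $g$ we have $g(\psi_t)=g(0)+g'(0)\psi_t+\int_0^\infty g''(r)\psi_{t+r}\,dr$. Thus \eqref{eq:gauge} implies
\begin{equation}\label{eq:moments}
 \mu\psi_t^2\le2pe^{-t},\qquad \mu e^{\psi_t/2}\le1+pe^{-t}.
\end{equation}

\begin{lemma}[Transfer to the indicator]\label{lem:transfer}
In the setting of Lemma~\ref{lem:gauge}, let $0<h\le1$. If $|\nu\psi_t-\mu\psi_t|\le\rho$ for $t\in\{-h,0,h\}$, then
\[
 |\nu(A^c)-p|\le ph+2\rho/h .
\]
\end{lemma}
\begin{proof}
Pointwise, $(\psi_0-\psi_h)/h\le\Ind_{A^c}\le(\psi_{-h}-\psi_0)/h$. By \eqref{eq:gauge}, the $\mu$-integral of the left side is at least $p(1-e^{-h})/h\ge p(1-h)$. That of the right side is at most $p(e^h-1)/h\le p(1+h)$. Replacing $\mu$ by $\nu$ changes each by at most $2\rho/h$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:smooth} and~\ref{thm:criterion}}
\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
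We may assume $\delta=\delta(\nu,\mu)\le1/16$. Let $A$ be reduced and $0<h\le1/2$. By \eqref{eq:moments}, $\Var_\mu\psi_t\le4$ for $|t|\le h$. Lemma~\ref{lem:transfer} with $\rho=2\delta$ gives $|\nu(A)-\mu(A)|\le h+4\delta/h$. Take $h=2\sqrt\delta$, or let $h\to0$ if $\delta=0$, and apply Lemma~\ref{lem:poly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $(Y_-,Y,Y_+)$ is admissible for $\varepsilon$, and let $\psi$ be convex and Lipschitz with $\Var_\mu\psi\le1$. Jensen's inequality gives $\E\psi(Y_-)\le\E\psi(Y)\le\E\psi(Y_+)$. Cauchy--Schwarz gives $|\E\psi(Y_\pm)-\mu\psi|\le\varepsilon$. Hence $\delta(Y,\mu)\le\varepsilon$, and Theorem~\ref{thm:smooth} yields $\dc(\nu,\mu)\le\varepsilon+4\sqrt\varepsilon$. Since $\M\le1$, the upper bound follows.

For the lower bound, put $\omega=\sqrt{\dc(\nu,\mu)}$ and $\varepsilon=48\omega$. We may assume $0<\varepsilon<1$. Choose a ball $B$ with $\mu(B^c)\le\omega$ and $\nu(B^c)\le\omega$. Let $\mathcal K$ be the set of triples $(\mu_-,\nu',\mu_+)$ of probability measures such that
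\[
 \nu'\le2(\nu|_B+\mu),\qquad \tv(\nu',\nu)\le\varepsilon,\qquad
 (1-\varepsilon)\mu\le\mu_\pm\le(1+\varepsilon)\mu .
\]
Identify these measures with their densities with respect to $\nu|_B+\mu$, which has a finite first moment. Then $\mathcal K$ is convex and weak-$*$ compact. For convex Lipschitz $\psi_-,\psi_+$, the functional
\[
 \mathcal L=(\nu'-\mu_+)\psi_++(\mu_--\nu')\psi_-
\]
is affine and continuous on $\mathcal K$. We show that each pair $(\psi_-,\psi_+)$ admits a point of $\mathcal K$ with $\mathcal L\le0$.

Subtracting constants, assume $\mu\psi_\pm=0$. Put $s_\pm=\mu|\psi_\pm|$ and
\[
 E=B\cap\{|\psi_-|\le s_-/\omega\}\cap\{|\psi_+|\le s_+/\omega\}.
\]
Markov's inequality gives $\mu(E^c)\le3\omega$. A set $\{r\le\psi_\pm\le t\}$ is a difference of nested convex sets. So the indicators of $E$ and of $E\cap\{\psi_\pm\le t\}$ are signed sums of at most four indicators of convex sets. On all these sets, $|\nu-\mu|$ is therefore at most $4\omega^2$. With $r=s_\pm/\omega$,
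\[
 \psi_\pm\Ind_E=r\Ind_E-\int_{-r}^r\Ind_{E\cap\{\psi_\pm\le t\}}\,dt,
 \qquad\text{so}\qquad |(\nu-\mu)(\psi_\pm\Ind_E)|\le12\omega s_\pm .
\]
Let $\nu'=(\nu|_E+\mu|_{E^c})/z$, where the total mass $z$ satisfies $|z-1|\le4\omega^2$. Then
\[
 |\nu'\psi_\pm|\le24\omega s_\pm=\varepsilon s_\pm/2,\qquad
 \tv(\nu',\nu)\le3\omega+8\omega^2\le\varepsilon .
\]
Let $\mu_\pm$ have $\mu$-density $1\pm\frac\varepsilon2(\sgn\psi_\pm-\mu\sgn\psi_\pm)$. Then $\mu_\pm\psi_\pm=\pm\varepsilon s_\pm/2$. This triple belongs to $\mathcal K$ and has $\mathcal L\le0$.

The pairs $(\psi_-,\psi_+)$ form a convex set on which $\mathcal L$ is affine. By the minimax theorem~\cite{fan}, a single point of $\mathcal K$ has $\mathcal L\le0$ for all pairs. Taking one function to be zero gives
\[
 \mu_-\psi\le\nu'\psi\le\mu_+\psi
\]
for every convex Lipschitz $\psi$, and hence for every convex $\psi$ by monotone convergence. By Strassen's theorem~\cite{strassen}, integrable laws ordered in this way are the marginals of a martingale. Therefore $\M(\nu,\mu)\le\varepsilon$.
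\end{proof}

\section{Hessians of Gaussian convolutions}\label{sec:hess}
\begin{lemma}[Small translations]\label{lem:shift}
Let $g$ have polynomial growth, and let $w>0$, $a\ge1$ and $\|y\|\le\sqrt w/a$. Then
\[
 |P_wg(x+y)-P_wg(x)|\le C\frac{\|y\|}{\sqrt w}
 \Bigl(a\,P_w|g|(x)+e^{-a^2/8}\sqrt{P_wg^2(x)}\Bigr).
\]
\end{lemma}
\begin{proof}
For $y\ne0$, put $\rho=\|y\|/\sqrt w\le1/a$ and $N=y^TG/\|y\|$. The difference equals $\E[g(x+\sqrt wG)(\Lambda-1)]$, where $\Lambda=e^{\rho N-\rho^2/2}$. On $\{|N|\le a\}$ we have $|\Lambda-1|\le C\rho a$. On the complement, apply H\"older's inequality with $(\E|\Lambda-1|^4)^{1/4}\le C\rho$ and $\P(|N|>a)\le2e^{-a^2/2}$.
\end{proof}

\begin{lemma}[One step for a convex function]\label{lem:step}
There is a universal $C_0\ge3$ with the following property. Let $\psi$ be convex with $0\le\psi(x)\le3+\|x\|^2$. Let $u=P_R\psi$, where $vI_d\preceq R\preceq3I_d$ and $v>0$. Let $\xi$ be centered, with $\|\xi\|\le\tau$ and covariance $\Sigma$. Suppose that $a\ge1$ and $2C_0\tau a^2\le\sqrt v$, and put
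\[
 b=C_0\tau a/\sqrt v,\qquad \theta=e^{-a^2/8}(d+\|x\|^2)/v .
\]
Then
\[
 P_{(1-b)\Sigma}u(x)-C\theta\tr\Sigma\le\E u(x+\xi)\le P_{(1+b)\Sigma}u(x)+C\theta\tr\Sigma .
\]
\end{lemma}
\begin{proof}
Put $w=v/2$ and fix a unit vector $z$. We have
\[
 \nabla^2P_w\psi(x)[z]=w^{-1}\E\bigl[\psi(x+\sqrt wG)((z^TG)^2-1)\bigr].
\]
Together with convexity, this shows that $g=\nabla^2P_{R-wI_d}\psi[z]$ and $P_wg=\nabla^2u[z]$ take values between $0$ and $C(d+\|x\|^2)/v$. By Lemma~\ref{lem:shift}, for $\|y\|\le3\tau a\le\sqrt w/a$,
\begin{equation}\label{eq:selfbound}
 |\nabla^2u(x+y)[z]-\nabla^2u(x)[z]|\le C\frac{a\|y\|}{\sqrt v}\,\nabla^2u(x)[z]+C\theta .
\end{equation}
Let $H=\frac12\inner{\Sigma}{\nabla^2u(x)}\ge0$. Taylor's formula and \eqref{eq:selfbound} give
\[
 |\E u(x+\xi)-u(x)-H|\le C\tau av^{-1/2}H+C\theta\tr\Sigma .
\]

For $0\le q\le2$, the heat equation gives
\[
 P_{q\Sigma}u(x)-u(x)=\tfrac12\int_0^q\E\inner{\Sigma}{\nabla^2u(x+y_r)}\,dr,\qquad y_r\sim\mathcal N(0,r\Sigma).
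\]
Here $\E\|y_r\|\le\sqrt2\tau$, and $\P(\|y_r\|>3\tau a)\le e^{-a^2/2}$ by Gaussian concentration. Use \eqref{eq:selfbound} when $\|y_r\|\le3\tau a$. Otherwise use the quadratic bound on the Hessian and Cauchy--Schwarz. This yields
\[
 |P_{q\Sigma}u(x)-u(x)-qH|\le C\tau av^{-1/2}H+C\theta\tr\Sigma .
\]
Take $q=1\pm b$. If $C_0$ is large, the term $bH$ dominates both errors that are proportional to $H$.
\end{proof}

The Hessian of a smoothed indicator is not positive, but log-concavity gives a substitute. Put $\zeta(x)=x\log(1/x)$ for $0<x\le1$.

\begin{lemma}[Smoothed indicators]\label{lem:ind}
Let $A$ be a polytope with nonempty interior, $f=P_w\Ind_A$ and $u=P_wf$. Then $\|\nabla^2u\|_{\rm F}\le1/w$. There are positive semidefinite matrix fields $\Pi$ and $B$ with
\begin{equation}\label{eq:traces}
 \tr\Pi\le-\tr\nabla^2u+\frac4wP_w\zeta(f),\qquad
 \|\Pi\|_{\rm F}\le\frac3w,\qquad \tr B\le\frac{\sqrt d}w,
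\end{equation}
such that, for $a\ge1$ and $\|y\|\le\sqrt w/a$,
\begin{equation}\label{eq:dominate}
 \pm\bigl(\nabla^2u(x+y)-\nabla^2u(x)\bigr)\preceq
 C\frac{\|y\|}{\sqrt w}\bigl(a\Pi(x)+e^{-a^2/8}B(x)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $H=\nabla^2f$ and $Q=\nabla f\nabla f^T/f$. By Pr\'ekopa's theorem, $f$ is log-concave, so $H\preceq Q$. Consequently $\pm H\preceq2Q-H$.

We have $wH(x)=\E[(\Ind_A(x+\sqrt wG)-\frac12)(GG^T-I_d)]$. For symmetric $S$, the variance of $S[G]$ is $2\|S\|_{\rm F}^2$. Duality gives $\|H\|_{\rm F}\le1/w$, and the same bound follows for $\nabla^2u=P_wH$.

Let $E=\{x+\sqrt wG\in A\}$, so that $\P(E)=f(x)$ and $\nabla f(x)=w^{-1/2}f(x)\E[G\mid E]$. For every $z\in\R^d$, Jensen's inequality gives $z^T\E[G\mid E]\le\|z\|^2/2+\log(1/f(x))$. Hence $\|\E[G\mid E]\|^2\le2\log(1/f(x))$ and
\[
 \tr Q\le2\zeta(f)/w\le1/w .
\]

Define
\[
 \Pi=P_w(2Q-H),\qquad B=\tfrac12\bigl(qI_d+q^{-1}P_w(H^2)\bigr),\qquad q=1/(w\sqrt d).
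\]
These fields satisfy \eqref{eq:traces}. For $g=H[z]$ we have $P_w|g|\le\Pi[z]$ and
\[
 \sqrt{P_wg^2}\le\|z\|\sqrt{P_w(H^2)[z]}\le B[z].
\]
Lemma~\ref{lem:shift} now gives \eqref{eq:dominate}.
\end{proof}

\section{Proof of Theorem~\ref{thm:mart}}\label{sec:mart}
\begin{lemma}[Growth and dilation]\label{lem:dilate}
Apply Lemma~\ref{lem:gauge} with $\mu=\gamma$. Let $\psi=\psi_t$ with $|t|\le1$, and let $L=\log(e/p)$. Then $\psi(x)\le3+\|x\|^2$. If $0\le s(\sqrt{dL}+L)\le c$, then
\[
 |P_{1+s}\psi(0)-\gamma\psi|\le Cp\,s(\sqrt{dL}+L).
\]
\end{lemma}
\begin{proof}
The relative entropy of $\mathcal N(x,I_d)$ with respect to $\gamma$ is $\|x\|^2/2$. Convexity, the entropy inequality and \eqref{eq:moments} give
\[
 \psi(x)\le\E\psi(x+G)\le2\log\gamma e^{\psi/2}+\|x\|^2\le3+\|x\|^2 .
\]

Put $q=2L$, and let $\rho$ be the density of $\mathcal N(0,(1+s)I_d)$ with respect to $\gamma$. All norms below are taken under $\gamma$. We have
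\[
 \log\rho(z)=\frac{s}{2(1+s)}(\|z\|^2-d)+O(s^2d),\qquad
 \E e^{r(\|Z\|^2-d)}\le e^{2r^2d}\quad(|r|\le1/4).
\]
These give $\|\log\rho\|_{2q}\le Cs(\sqrt{dL}+L)$ and $\|\rho\|_{2q}\le C$. Since $|\rho-1|\le|\log\rho|\max\{1,\rho\}$, we obtain $\|\rho-1\|_q\le Cs(\sqrt{dL}+L)$.

The conjugate exponent $q'$ lies in $[1,2]$, so $\psi^{q'}\le\psi+\psi^2$. By \eqref{eq:gauge} and \eqref{eq:moments}, $\|\psi\|_{q'}\le(3ep)^{1-1/q}\le Cp$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mart}]
We first prove \eqref{eq:rel}. By Lemma~\ref{lem:poly}, and after decreasing $c$, it suffices to treat polytopes with nonempty interior. Let $\psi$ be as in Lemma~\ref{lem:dilate}, and put
\[
 \ell=L+\log(d/\tau),\qquad \eta=\varepsilon+\tau\sqrt\ell,\qquad a=4\sqrt\ell,\qquad
 v_k=1-t_k+\eta,\qquad b_k=C_0\tau a/\sqrt{v_k}.
\]
We have $\tau L^{3/2}\le\kappa$ and $\tau\log^{3/2}(d/\tau)\le C(\tau\sqrt d)^{2/3}\le C\kappa^{2/3}$. Thus $\tau\ell^{3/2}\le C\kappa^{2/3}$, and
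\[
 \tau\ell=(\tau\sqrt\ell)^{1/2}(\tau\ell^{3/2})^{1/2}\le C\kappa^{1/3}\sqrt\eta .
\]
For small $c$, the condition $2C_0\tau a^2\le\sqrt{v_k}$ of Lemma~\ref{lem:step} therefore holds. In particular $b_k\le1/2$.

Let $T$ be the largest $k\le n$ such that $\|V_i-t_iI_d\|\le\varepsilon$ for all $i\le k$. Then $\{k\le T\}\in\F_{k-1}$ and $\P(T<n)=\alpha$. For $i\le T$ we have $t_i-t_{i-1}\le2\varepsilon+\tau^2\le3\eta$, so $v_{i-1}\le4v_i$. The sequence $b_k$ is nondecreasing. Summation by parts gives, for $k\le T$,
\[
 \Bigl\|\sum_{i\le k}b_i\Sigma_i\Bigr\|\le\sum_{i\le k}b_i(t_i-t_{i-1})+2b_k\varepsilon
 \le2C_0\tau a\int_0^1\frac{dt}{\sqrt{1-t}}+\varepsilon\le C_1\eta ,
\]
where $C_1$ is universal. Put $\sigma^2=(3+C_1)\eta$, $s_-=2\eta$ and $s_+=4\sigma^2+(1+C_1)\eta$, and define
\[
 R_k^\pm=(1+s_\pm)I_d-\sum\nolimits_{i\le k}(1\pm b_i)\Sigma_i .
\]
These matrices are predictable. For $k\le T$ they satisfy
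\begin{equation}\label{eq:R}
 v_kI_d\preceq R_k^-\preceq(1-t_k+\sigma^2)I_d,\qquad
 (1-t_k+4\sigma^2)I_d\preceq R_k^+\preceq3I_d .
\end{equation}

Let $U_k^\pm=P_{R_k^\pm}\psi(M_k)$. Since $R_{k-1}^\pm=R_k^\pm+(1\pm b_k)\Sigma_k$, Lemma~\ref{lem:step} applied conditionally gives, on $\{k\le T\}$,
\[
 \pm\E[U_k^\pm-U_{k-1}^\pm\mid\F_{k-1}]\le C\eta^{-1}e^{-a^2/8}(d+\|M_{k-1}\|^2)\tr\Sigma_k .
\]
We have $\tr V_T\le2d$, and Doob's inequality gives $\E\max_{k\le T}\|M_k\|^2\le8d$. Also $e^{-a^2/8}\le(p\tau/d)^2$ and $\tau\le\eta$. The expected sum of the errors is therefore at most $Cp\eta$. As $U_0^\pm=P_{1+s_\pm}\psi(0)$, Lemma~\ref{lem:dilate} yields
\begin{equation}\label{eq:U}
 \E U_T^+\le\gamma\psi+Cp\kappa,\qquad \E U_T^-\ge\gamma\psi-Cp\kappa .
\end{equation}

Let $M^*=M_T+\sqrt{1-t_T}\,G'$, which equals $M_n$ when $T=n$. Let $F(r)=\E\psi(M^*+rG)$. For convex $\psi$, the value $P_R\psi$ increases with $R$ in the semidefinite order. So \eqref{eq:R} gives $F(\sigma)\ge\E U_T^-$ and $F(2\sigma)\le\E U_T^+$. The function $F$ is convex and even. Hence
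\[
 2F(\sigma)-F(2\sigma)\le F(0)\le F(2\sigma).
\]
With \eqref{eq:U}, this gives $|\E\psi(M^*)-\gamma\psi|\le Cp\kappa$. Lemma~\ref{lem:transfer} with $h=\sqrt\kappa$ shows that $|\P(M^*\notin A)-p|\le Cp\sqrt\kappa$. This proves \eqref{eq:rel}.

For \eqref{eq:abs}, let $\beta=d^{1/4}(\varepsilon+\tau\sqrt{\log(d/\tau)})^{1/2}$. We may assume that $\beta$ is below a small universal constant. We always have $\kappa\le3\beta^2L^{3/2}$. If $p\ge\beta$, then $\kappa\le c$, and \eqref{eq:rel} bounds the error by $C\beta pL^{3/4}+\alpha\le C\beta+\alpha$. If $p<\beta$, intersect $A$ with a halfspace so that the complement of the intersection has Gaussian measure $\beta$. The first case then gives $\P(M_n\notin A)\le C\beta+\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{thm:be}}\label{sec:be}
\subsection{Removing the smoothing}
\begin{lemma}[Comparison with the unsmoothed law]\label{lem:remove}
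Let $W$ be any random vector, $\sigma>0$, $a\ge1$ and $q=2d^{1/8}$. If $\dc(W+sG,Z)\le\Delta'$ for $s=\sigma$ and for $s=q\sigma$, then
\[
 \dc(W,Z)\le17\Delta'+Cd^{3/8}a\sigma+Ce^{-a^2/2}.
\]
\end{lemma}
\begin{proof}
Write a polytope as $A=\{\phi\le0\}$, where $\phi(x)=\max_j(\theta_j^Tx-h_j)$ and the $\theta_j$ are unit vectors. The coarea formula and Ball's bound give $\P(y<\phi(Z)\le y+r)\le4d^{1/4}r$ for all $y$ and $r>0$.

Let $Y_s=\phi(W+sG)$, and let $J$ be the first maximizing index at $W$. Then $N=\theta_J^TG$ is standard normal. The map $s\mapsto Y_s$ is convex, with right derivative at least $N$ at zero. Consider the event
\[
 \mathcal G=\{N\ge-a,\ \|G\|\le\sqrt d+a\},\qquad \P(\mathcal G^c)\le2e^{-a^2/2}.
\]
On $\mathcal G$ we have $Y_{s'}\ge Y_s-as'$ for $0\le s\le s'$. In particular,
\[
 \P(W\notin A)\le\P(Y_\sigma>-a\sigma)+\P(\mathcal G^c)
 \le\P(Z\notin A)+\Delta'+4d^{1/4}a\sigma+\P(\mathcal G^c).
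\]

For the other direction, convexity gives $Y_{q\sigma}\ge qY_\sigma$ on $\{Y_0\le0\}$. Therefore, for $y>0$,
\begin{align*}
 \P(Y_0\le0,\ y/q<Y_\sigma\le y)&\le\P(Y_\sigma\le y<Y_{q\sigma})\\
 &=\P(Y_\sigma\le y)-\P(Y_{q\sigma}\le y)+\P(Y_{q\sigma}\le y<Y_\sigma)\\
 &\le2\Delta'+\P(y<Y_\sigma\le y+qa\sigma)+\P(\mathcal G^c)\\
 &\le4\Delta'+4d^{1/4}qa\sigma+\P(\mathcal G^c).
\end{align*}
On $\{Y_0\le0\}\cap\mathcal G$ we have $Y_\sigma\le\sigma\|G\|\le q^4a\sigma$. Sum the last display over $y=q^ia\sigma$, $1\le i\le4$, and add
\[
 \P(Y_\sigma\le a\sigma)\le\P(Z\in A)+\Delta'+4d^{1/4}a\sigma .
\]
This bounds $\P(W\in A)-\P(Z\in A)$ as claimed. Lemma~\ref{lem:poly} finishes the proof.
\end{proof}

\subsection{Interpolation parameters}
Put $\ell=\log(e+1/\lambda)$ and $\beta(\lambda)=\lambda(\sqrt d+d^{3/8}\ell^{5/2})$. We choose a large constant $C_1$, then a large $C_2$, and then a small $c$. We may assume $\beta(\lambda)\le c$. Until the last step of each proof, constants $C$ do not depend on $C_2$.

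Let $\sigma=C_2\lambda\ell$ and $s\in\{\sigma,2d^{1/8}\sigma\}$. For small $c$ we have $s^2\sqrt d\le\beta(\lambda)\le1$. For $0\le t\le1$, define
\[
 r=r(t)=1-t+s^2,\qquad a=a(t)=\sqrt{8\log(4/r)},\qquad b=b(t)=C_1\lambda a/\sqrt r .
\]
Then $e^{-a^2/8}=r/4$ and $1\le a\le6\sqrt\ell$. For large $C_2$, also $b\le1/2$. Direct integration gives
\begin{equation}\label{eq:integrals}
 \int_0^1b\,dt\le C\lambda,\qquad
 \int_0^1\frac b{\sqrt r}\,dt\le C\lambda\ell^{3/2},\qquad
 \int_0^1\frac br\,dt\le\frac C{C_2}.
\end{equation}
We apply Lemma~\ref{lem:ind} to a fixed polytope $A$, always with $r/4\le w\le3r/4$. For $C_2\ge60$, \eqref{eq:dominate} then holds whenever $\|y\|\le5\lambda\sqrt\ell$.

\begin{lemma}[Mass of the boundary layer]\label{lem:layer}
Let $r/4\le w\le3r/4$, $f=P_w\Ind_A$, and $0\le t'\le1$ with $t'+w\ge1/4$. Every random vector $X$ satisfies
\[
 \E P_w\zeta(f)(X)\le C\ell d^{1/4}\sqrt r+\dc(X,\sqrt{t'}Z).
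\]
\end{lemma}
\begin{proof}
The superlevel sets of $f$ are convex, and $\zeta$ has total variation $2/e<1$. Adding an independent vector to both arguments does not increase $\dc$. Hence replacing $X$ by $\sqrt{t'}Z$ changes the left side by at most $\dc(X,\sqrt{t'}Z)$.

For $X'\sim\mathcal N(0,(t'+w)I_d)$, inequality \eqref{eq:ns} after rescaling gives
\[
 \E[f(1-f)(X')]=\tfrac12\P\bigl(\Ind_A(X'+\sqrt wG)\ne\Ind_A(X'+\sqrt wG')\bigr)\le Cd^{1/4}\sqrt w .
\]
Finally, $\zeta(x)\le4\ell x(1-x)+\lambda$ on $(0,1]$, and $\lambda\le\sqrt r$.
\end{proof}

\subsection{Dependency graphs}
\begin{proof}[Proof of Theorem~\ref{thm:be}\textup{(b)}]
Write $\Delta=\dc(W,Z)$. Since $I_d\preceq D\sum_i\Var(\xi_i)$, we have $KD\ge1$. Put $\widehat\Sigma=\sum_i\xi_i\xi_i^T$. Terms indexed by nonadjacent vertices are independent, so
\[
 \E\|\widehat\Sigma-\E\widehat\Sigma\|_{\rm F}^2\le D\sum\nolimits_i\E\|\xi_i\|^4\le KD\tau^2d .
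\]
Consequently
\begin{equation}\label{eq:hat}
 \E\widehat\Sigma\preceq KI_d,\qquad
 \E\|\widehat\Sigma-\E\widehat\Sigma\|_{\rm F}\le K\lambda\sqrt d,\qquad \E\|\widehat\Sigma\|\le2K .
\end{equation}

For either choice of sign, let
\[
 v(t)=s^2+\int_t^1(1\mp b),\qquad w=v(t)/2,\qquad u=P_{v(t)}\Ind_A,\qquad F_\pm(t)=\E u(\sqrt tW).
\]
Then $r/4\le w\le3r/4$. With $\mathcal H(x)=\nabla^2u(\sqrt t\,x)$, the heat equation gives, for $0<t<1$,
\begin{equation}\label{eq:deriv}
 2F_\pm'(t)=\pm b\,\E\tr\mathcal H(W)+\mathcal R,\qquad
 \mathcal R=t^{-1/2}\E[W^T\nabla u(\sqrt tW)]-\E\tr\mathcal H(W).
\end{equation}

Let $S_i=\sum_{j\in N_i}\xi_j$, and let $(\xi_i')$ be an independent copy of the array. The vector $\xi_i$ is centered and independent of $W-S_i$, and $I_d=\sum_i\sum_{j\in N_i}\E\xi_i\xi_j^T$. Hence
\[
 \mathcal R=\sum_i\sum_{j\in N_i}\Bigl(\int_0^1\E\mathcal H(W-hS_i)[\xi_i,\xi_j]\,dh-\E\mathcal H(W)[\xi_i',\xi_j']\Bigr).
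\]
The vector $W_{ij}=W-\sum_{k\in N_i\cup N_j}\xi_k$ is independent of $(\xi_i,\xi_j)$. Therefore
\[
 \E\mathcal H(W_{ij})[\xi_i,\xi_j]=\E\mathcal H(W_{ij})[\xi_i',\xi_j'].
\]
Subtract this quantity from both terms in the sum for $\mathcal R$. All arguments of $\mathcal H$ lie within $2D\tau\le2\lambda$ of $W$. By \eqref{eq:dominate}, each resulting difference of Hessians lies between $\pm\mathcal E$, where
\[
 \mathcal E=CD\tau w^{-1/2}\bigl(a\Pi+e^{-a^2/8}B\bigr)(\sqrt tW).
\]
If $\pm S\preceq\mathcal E$, polarization gives $|S[z,z']|\le\frac12(\mathcal E[z]+\mathcal E[z'])$. It follows that
\[
 |\mathcal R|\le D\,\E\inner{\widehat\Sigma+\E\widehat\Sigma}{\mathcal E}.
\]
By \eqref{eq:traces} and \eqref{eq:hat},
\[
 \E\inner{\widehat\Sigma}{\Pi}\le K\E\tr\Pi+3K\lambda\sqrt d/w,\qquad
 \E\inner{\widehat\Sigma}{B}\le2K\sqrt d/w,
\]
and the same bounds hold with $\E\widehat\Sigma$ in place of $\widehat\Sigma$. For a sufficiently large universal $C_1$, we conclude that
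\begin{equation}\label{eq:rem}
 |\mathcal R|\le b\,\E\tr\Pi(\sqrt tW)+Cb\lambda\sqrt d/r+C\lambda\sqrt{d/r}.
\end{equation}

Insert the first bound of \eqref{eq:traces} into \eqref{eq:rem}. For either sign, its term $-b\,\E\tr\mathcal H(W)$ cancels the Hessian term of $\pm2F_\pm'$ in \eqref{eq:deriv}. Since $t+w\ge1/4$, Lemma~\ref{lem:layer} gives
\begin{equation}\label{eq:key}
 \pm F_\pm'(t)\le Cb\Bigl(\frac{\ell d^{1/4}}{\sqrt r}+\frac{\Delta+\lambda\sqrt d}r\Bigr)+C\lambda\sqrt{d/r}.
\end{equation}
By \eqref{eq:integrals}, the integral of the right side is at most $C\beta(\lambda)+C\Delta/C_2$.

At the endpoints, $F_\pm(1)=\P(W+sG\in A)$ and $F_\pm(0)=\P(\sqrt{v(0)}Z\in A)$. We have $v(0)\ge1/2$ and $|v(0)-1|\le s^2+C\lambda$. Pinsker's inequality gives $|F_\pm(0)-\gamma(A)|\le C\sqrt d\,|v(0)-1|\le C\beta(\lambda)$. Using both signs and taking the supremum over $A$,
\[
 \dc(W+sG,Z)\le C\beta(\lambda)+C\Delta/C_2 .
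\]
Fix $C_2$ so large that $17C/C_2\le1/4$. Lemma~\ref{lem:remove}, with $\sqrt{2\ell}$ in place of $a$, yields $\Delta\le C\beta(\lambda)+\Delta/4$.
\end{proof}

\subsection{Martingales with constant conditional covariance}
\begin{proof}[Proof of Theorem~\ref{thm:be}\textup{(a)}]
Here $\lambda=\tau$ and $d/n\le\tau^2$. Put
\[
 \Delta_k=\dc(M_k,\sqrt{k/n}\,Z),\qquad \Delta^*=\max\nolimits_{n/2\le k\le n}\Delta_k .
\]
Let $r_k,a_k,b_k$ be the values of $r,a,b$ at $t=k/n$. For either sign, define
\[
 v_k=s^2+n^{-1}\sum\nolimits_{i>k}(1\mp b_i),\qquad F_k=\E P_{v_k}\Ind_A(M_k).
\]
Fix $k\ge1$, and let $w=v_k/2$, $u=P_{v_k}\Ind_A$ and $h=(1\mp b_k)/n$. Then
\[
 F_k-F_{k-1}=\E[u(M_k)-u(M_{k-1})]-\E[P_hu(M_{k-1})-u(M_{k-1})].
\]
Expand the first term by Taylor's formula, using $\Sigma_k=I_d/n$ and \eqref{eq:dominate}. For the second, write
\[
 P_hu(x)-u(x)=\tfrac12\int_0^h\E\tr\nabla^2u(x+\sqrt qG)\,dq .
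\]
For $q\le h$ we have $\E\|\sqrt qG\|\le2\tau$ and $\P(\|\sqrt qG\|>5\tau\sqrt\ell)\le\tau^2$. Use \eqref{eq:dominate} outside this exceptional event, and $|\tr\nabla^2u|\le\sqrt d/w$ on it. Since $\tau\le\sqrt{r_k}$, for large $C_1$ we obtain
\[
 2n(F_k-F_{k-1})=\pm b_k\E\tr\nabla^2u(M_{k-1})+\mathcal R_k,\qquad
 |\mathcal R_k|\le b_k\E\tr\Pi(M_{k-1})+C\tau\sqrt{d/r_k}.
\]
The Hessian terms cancel as before, by \eqref{eq:traces}. If $k-1\ge n/2$, apply Lemma~\ref{lem:layer} with $t'=(k-1)/n$. If $k-1<n/2$, use $\zeta\le1\le C\sqrt{r_k}$. In both cases, $\pm n(F_k-F_{k-1})$ is at most the right side of \eqref{eq:key} at $t=k/n$, with $\Delta^*$ in place of $\Delta$.

Since $1/n\le s^2$, we have $r_{k-1}\le2r_k$. The sums over $k$ are therefore bounded by constant multiples of the corresponding integrals. The endpoint comparison and Lemma~\ref{lem:remove} apply as in part (b) and give
\[
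 \Delta_n\le C\beta(\tau)+\tfrac14\Delta^* .
\]
With $C\ge1/c$, this inequality also holds when $\beta(\tau)>c$.

Apply it to $(\sqrt{n/m}\,\xi_k)_{k\le m}$ for each $1\le m\le n$. Since $\beta(\sqrt{n/m}\,\tau)\le\sqrt{n/m}\,\beta(\tau)$,
\[
 \Delta_m\le C\sqrt{n/m}\,\beta(\tau)+\tfrac14\max\nolimits_{m/2\le k\le m}\Delta_k .
\]
Thus $\Theta=\max_m\sqrt{m/n}\,\Delta_m$ satisfies $\Theta\le C\beta(\tau)+\sqrt2\,\Theta/4$. Hence $\Delta_n\le\Theta\le C\beta(\tau)$.
\end{proof}

\appendix
\section{Proof of the lower bound}\label{sec:lower}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Decreasing $\varepsilon$ only strengthens the assumptions, so we may assume $\varepsilon\le d^{-1/2}/2$. Let $X=\sqrt{1-\varepsilon}\,G$ and $Y=X+\sqrt\varepsilon\,G'$. We first find a convex polyhedron $A$ with
\begin{equation}\label{eq:sens}
 \P(\Ind_A(X)\ne\Ind_A(Y))\ge cd^{1/4}\sqrt\varepsilon .
\end{equation}
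For $d$ below any fixed constant, a halfspace through the origin suffices. Its probability in \eqref{eq:sens} is $\pi^{-1}\arcsin\sqrt\varepsilon$.

For large $d$, let $\varphi$ and $\bar\Phi$ be the standard normal density and tail function. Take a Poisson number, with mean $N=1/\bar\Phi(d^{1/4})$, of independent standard Gaussian vectors $\theta_j$. Put $A=\bigcap_j\{x:\theta_j^Tx\le d^{3/4}\}$.

There are universal $c_1,C>0$ such that the following holds with probability at least $1/2$. Both $\|X\|$ and $\|Y\|$ are within $C$ of $\sqrt d$, and the angle $\vartheta$ between $X$ and $Y$ satisfies $\sin\vartheta\ge c_1\sqrt\varepsilon$. Indeed, the component of $Y-X$ orthogonal to $X$ has norm of order $\sqrt{\varepsilon d}$. Fix such a pair, and label it $x,y$ so that $\|x\|\le\|y\|$. The numbers $r=d^{3/4}/\|y\|$ and $r'=d^{3/4}/\|x\|\ge r$ both equal $d^{1/4}+O(d^{-1/4})$.

The number of constraints that exclude $x$ is Poisson with mean $N\bar\Phi(r')\le C$. For a single constraint, write
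\[
 \theta^Ty/\|y\|=g_1,\qquad \theta^Tx/\|x\|=g_1\cos\vartheta+g_2\sin\vartheta,
\]
with $g_1,g_2$ independent and standard normal. If $r<g_1\le r+c_1\sqrt\varepsilon$ and $g_2\le-1$, the constraint excludes $y$ and admits $x$. Since $r\sqrt\varepsilon\le C$, the number of such constraints is Poisson with mean at least $cN\varphi(r)\sqrt\varepsilon\ge cd^{1/4}\sqrt\varepsilon$. The two counts are independent. So $\P(x\in A,\ y\notin A)\ge cd^{1/4}\sqrt\varepsilon$. By Fubini's theorem, some realization of $A$ satisfies \eqref{eq:sens}.

Let $S_k$ be the random walk with independent steps uniform on $\{\pm\sqrt{d/n}\,e_j:j\le d\}$, where the $e_j$ are the standard basis vectors. Put $t_k=k/n$ and $m=\lceil(1-\varepsilon)n\rceil$. Let $M^{(1)}$ be the walk stopped at time $m$ if $S_m\in A$. Let $M^{(2)}$ be the walk stopped at time $m$ if $S_m\notin A$. Both are martingales with $\|V_k-t_kI_d\|\le\varepsilon$ for all $k$, and their steps have norm at most $\tau$ for large $n$. Moreover,
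\[
 \P(M_n^{(1)}\in A)-\P(M_n^{(2)}\in A)=\P(\Ind_A(S_m)\ne\Ind_A(S_n)).
\]
With $d$ and $A$ fixed, the central limit theorem shows that the right side converges to the probability in \eqref{eq:sens}. For large $n$, one of the two martingales is therefore at distance at least $cd^{1/4}\sqrt\varepsilon$ from $Z$.
\end{proof}

\end{document}
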